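\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Zt{\mathbb Z/2}
\def\M{\mathcal M}
\def\I{\mathcal I}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\cL{\mathcal L}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\Ext{\mathfrak E}
\def\eps{\varepsilon}
\def\br{\mathrm{br}}
\def\loc{\mathrm{loc}}

\begin{document}

\title[The singular set of $\Zt$ harmonic spinors]{Regularity of the singular set of $\Zt$ harmonic spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the singular set of a $\Zt$ harmonic spinor on a Riemannian manifold of dimension three or four is a $C^\infty$ submanifold near every point of frequency $1/2$, with no a priori assumption on that set. We also prove that its branching part is $C^\infty$ on an open dense subset.

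In every dimension and for every operator of Dirac type, we show that a $C^1$ branching set is $C^\infty$ wherever the order of vanishing is finite and locally minimal. The proofs treat the unknown singular set as the boundary value in a boundary value problem for a first order wedge operator.
\end{abstract}

\maketitle

\section{Introduction}

We show in this paper that the singular set of a $\Zt$ harmonic spinor is smooth at its nondegenerate points, and that its branching part is smooth on an open dense subset. These spinors arise as renormalized limits of divergent sequences of solutions of equations of gauge theory, see e.g.\ \cite{HaWa15,Ta13}. Their singular set is produced by the limit, and nothing about it is prescribed. We first recall the objects, and then explain the results and the method.

Let $\M$ be a Riemannian manifold of dimension $n\ge3$, let $S$ be a real Clifford module with compatible metric and connection, and let $A$ be its Dirac operator. All these data are $C^\infty$. Following Taubes \cite{Ta14}, a $\Zt$ harmonic spinor consists of a closed nowhere dense set $Z$, a Euclidean line bundle $\I\to\M\setminus Z$, and a section $\Phi$ of $S\otimes\I$ such that
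\begin{equation}\label{Spinor}
\begin{gathered}
A\Phi=0\text{ in }\M\setminus Z,\qquad |\nabla\Phi|\in L^2_\loc(\M),\\
|\Phi|\text{ extends to a H\"older continuous function with zero set }Z.
\end{gathered}
\end{equation}
The choice $A=d+d^*$ covers $\Zt$ harmonic forms. The branching set $Z_\br$ consists of the points of $Z$ in no neighborhood of which $\I$ is trivial. The order of vanishing at $p\in Z$ is
\begin{equation}\label{Order}
\ord_p\Phi=\liminf_{s\to0}\frac{\log\big(s^{-n/2}\|\Phi\|_{L^2(B_s(p))}\big)}{\log s}.
\end{equation}
In dimensions three and four it is finite and equals Almgren's frequency at $p$. The basic example is $z^{1/2}c$ on $\C\times\R^{n-2}$ with $c$ a constant spinor. Its order is $1/2$.

There is a gap between what is known about $Z$ and what is assumed in applications. For $n=3,4$, Taubes \cite{Ta14} proved that $Z$ has Hausdorff dimension at most $n-2$ and that an open dense subset of $Z_\br$ is a $C^1$ submanifold. Zhang \cite{Zh22} proved that $Z$ is rectifiable. The deformation and gluing theories of Donaldson \cite{Do21} and Parker \cite{Pa23,Pa24}, on the other hand, start from a \emph{smooth} $Z$ along which $\Phi$ vanishes to order exactly $1/2$. To our knowledge it has remained open whether the condition on the order forces smoothness, and whether Taubes' submanifold is any better than $C^1$.

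Theorem~\ref{MainTheorem} answers both questions. For $n=3,4$ the order is at least $1/2$ everywhere on $Z$, the points where it equals $1/2$ form an open subset of $Z$ which is a $C^\infty$ submanifold of codimension two, and an open dense subset of $Z_\br$ is a $C^\infty$ submanifold. In particular, the usual nondegeneracy condition $|\Phi|\ge\kappa\dist(\cdot,Z)^{1/2}$ by itself makes all of $Z$ smooth (Corollary~\ref{Nondegenerate}). Theorem~\ref{C1Theorem} holds in every dimension and for every operator of Dirac type. It asserts that a $C^1$ branching set is $C^\infty$ near each point where the order has a finite local minimum.

The idea of the proof comes from the theory of first order wedge operators of Krainer and Mendoza \cite{KrMe16}. They assign to an element of the maximal domain a trace, which is a section of a bundle of singular solutions over the edge and is computed by Green's formula. They lift traces to the interior with an extension operator that cuts off tangential frequency $\lambda$ at distance $1/\lambda$ from the edge. The space in which boundary value problems are posed then splits as the minimal domain plus the range of that operator, and ellipticity is decided by comparing the boundary condition with the kernel bundle of the normal family.

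We use such an extension operator $\Ext$ as a change of variables. If $Z$ is the graph $z=g(y)$, the map $(z,y)\mapsto(z+\Ext g,y)$ straightens it. A variation $w$ of the straightened spinor and a variation $e$ of $g$ enter the linearization at $z^{1/2}c$ only through
\begin{equation*}
w-\tfrac12z^{-1/2}(\Ext e)c.
\end{equation*}
This is the splitting just described: $w$ lies in the minimal domain, and the displacement of the singular set has become the trace $-\frac12ec$. So the linearized problem is a boundary value problem, with the condition that the trace lie in the line $\C c$. In Section~\ref{sec-Kernel} we show that this condition satisfies the injective half of the Shapiro--Lopatinskii condition for every $c\ne0$ and in every dimension. The outcome is an estimate for $(w,e)$ in $H^1\oplus H^{1/2}$ with no loss of derivatives. From it we derive $C^{1,1/2}$ regularity in Sections~\ref{sec-Linear} and~\ref{sec-Flat}, and $C^\infty$ regularity in Section~\ref{sec-Tangential}. A stopping time argument in Section~\ref{sec-Main} removes the assumption that $Z$ is a graph.

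The theorems of \cite{KrMe16} need a smooth edge, so we prove the linear estimates directly. The indicial roots are constant in our situation, and the trace space of variable order used there reduces to $H^{1/2}$. The facts that we borrow from \cite{Ta14} are collected in Appendix~\ref{app-Frequency}.

\medskip
The closest earlier results concern two-valued harmonic functions on Euclidean space that are Dirichlet minimizing or $C^{1,\mu}$. Krummel and Wickramasekera \cite{KrWi13} proved $C^{1,\alpha}$ regularity of their branch sets at points of minimal frequency. Krummel \cite{Kr14} proved analyticity where the frequency is constant, by a partial Legendre transformation, and also treated two-valued minimal graphs. We claim nothing new when the metric and the connection are flat.

The ellipticity of the linearized problem along a given singular set is due to Takahashi \cite{Tk23} and Parker \cite{Pa23} in dimension three. Bera and Walpuski \cite{BeWa25} developed a general theory of boundary conditions for these twisted Dirac operators. Diffeomorphisms that depend on the tangential frequency were used by Parker in \cite{Pa24}. The iteration in Section~\ref{sec-Flat} follows Campanato's scheme, see \cite{Gi83}, and Section~\ref{sec-Tangential} is an elementary form of Bony's paralinearization \cite{Bo81}.

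\medskip
Finally, a word on the scope of the results. The set $Z$ need not be a manifold everywhere, as the examples of Taubes and Wu \cite{TaWu20} show. We do not describe $Z$ at points where the order jumps, and we do not prove that such points are absent for generic metrics.

\section{Dirac operators along an edge}\label{sec-Setup}

A first order operator $A$ with smooth coefficients, acting between Euclidean vector bundles of the same rank, is of \emph{Dirac type} if in coordinates and orthonormal frames
\begin{equation*}
A=\sum a^j(x)\partial_j+b(x),\qquad a(\xi)^Ta(\xi)=|\xi|^2,\quad\text{where }a(\xi)=\sum\xi_ja^j.
\end{equation*}
It acts on sections twisted by $\I$, because the transition functions of $\I$ are $\pm1$.

Fix $p\in\M$ and put $q=n-2$. Choose coordinates $x=(z,y)\in\C\times\R^q$ that are centered and orthonormal at $p$, and write $z=re^{i\vartheta}$. After multiplying $A$ by $a^1(0)^T$ we have $a^1(0)=I$. The matrices $J=a^2(0)$ and $\gamma_j=a^{j+2}(0)$ are then skew, anticommute, and have square $-I$. We write $S$ also for the fiber and let $i$ act on it as $J$. The $\gamma_j$ are antilinear. All inner products are real. The principal part of $A$ at $p$ and its formal adjoint are
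\begin{equation*}
A_0=2\bar\partial+T,\qquad A_0^\star=-2\partial+T,\qquad T=\sum\gamma_j\partial_{y_j}.
\end{equation*}
The operator $T$ is symmetric, $T^2=|D|^2$ with $|D|=(-\Delta_y)^{1/2}$, and $A_0^\star A_0=-\Delta$. In polar coordinates $A_0$ is an elliptic wedge operator with edge $\{z=0\}$. Unless we say otherwise, constants $C$ depend only on $n$, the rank of $S$, and bounds for the coefficients near $p$. They do not change when the coordinates are rotated.

An \emph{odd function} is an $S$-valued function of $(r,\vartheta,y)$ that changes sign under $\vartheta\mapsto\vartheta+2\pi$. Let $B'_s(y_0)$ be the ball in $\R^q$ and $Q_s(y_0)=\{r<s\}\times B'_s(y_0)$. The center is often omitted. We write $H^1(Q_s)$ for the space of odd functions with square integrable gradient. Their Fourier modes in $\vartheta$ lie in $\frac12+\mathbb Z$, so
\begin{equation}\label{Hardy}
\|w/r\|_{L^2(Q_s)}\le2\|\nabla w\|_{L^2(Q_s)}.
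\end{equation}
It follows that $H^1(Q_s)$ embeds compactly in $L^2(Q_s)$. It also follows that a compactly supported $w\in H^1$ is a limit of smooth odd functions vanishing near the edge. For such $w$ we therefore have
\begin{equation}\label{Minimal}
\|A_0w\|_{L^2}=\|\nabla w\|_{L^2}.
\end{equation}

For $e:B\subset\R^q\to\C$ let $[e]_B^2=\iint_{B\times B}|e(y)-e(y')|^2|y-y'|^{-q-1}\,dy\,dy'$ be the $H^{1/2}$ seminorm. We use the normalized quantities
\begin{equation*}
\|f\|_s=s^{-\frac{n-1}2}\|f\|_{L^2(Q_s)},\qquad
\|(w,e)\|_s=\|\nabla w\|_s+s^{-\frac{n-1}2}[e]_{B'_{2s}},
\end{equation*}
and write $\|\cdot\|_{s,y_0}$ to indicate the center. The second quantity is independent of $s$ and $y_0$ if $e$ is affine and $w$ is a homogeneous function of $z$ of degree $1/2$.

Let $\Delta_hf=f(z,y+h)-f(z,y)$. We use two standard facts about differences, see \cite{Ni75}. First, for $|h|<s/4$,
\begin{equation}\label{HalfGain}
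\|\Delta_hw\|_{L^2(Q_{s/2})}+\|\Delta_he\|_{L^2(B'_s)}\le C_s|h|^{1/2}\|(w,e)\|_s.
\end{equation}
Second, if $f\in L^2_\loc$ and $\Delta_h^Mf=O(|h|^m)$ in $L^2_\loc$ for some $M$, then $\partial_y^\nu f\in L^2_\loc$ for $|\nu|<m$, with the corresponding bounds.

\section{The extension operator}\label{sec-Extension}

Fix an even function $\phi\in C_c^\infty(B'_1(0))$ with integral one, and set
\begin{equation*}
\Ext e(z,y)=\int e(y-ry')\phi(y')\,dy'.
\end{equation*}
This is a version of the extension operator of \cite[Section 7]{KrMe16} with a compactly supported kernel. It commutes with translations in $y$ and reproduces affine functions. Its values on $Q_s$ depend only on $e|_{B'_{2s}}$. Let $\|\cdot\|_*$ denote the norm of $L^2(dx/r)=L^2(dr\,d\vartheta\,dy)$. Fix a cut-off function $\chi=\chi_1(z)\chi_0(y)$ supported in $Q_1$ and equal to $1$ on $Q_{1/2}$.

\begin{lemma}\label{ExtLemma}
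On $Q_s$ we have $\|\nabla\Ext e\|_*\le C[e]_{B'_{2s}}$, also for $s=\infty$, and $\|\Ext e\|_*\le Cs^{1/2}\|e\|_{L^2(B'_{2s})}$. On $\R^n$ we have
\begin{equation}\label{Commutator}
\|\nabla\Ext(\chi_0e)-\chi\nabla\Ext e\|_*\le C\|e\|_{L^2(B'_2)}.
\end{equation}
\end{lemma}

\begin{proof}
The bound for $\Ext e$ is Young's inequality. We have
\begin{equation*}
\nabla\Ext e=r^{-1}\int e(y-ry')\phi^\sharp(y',\vartheta)\,dy',
\end{equation*}
where $\phi^\sharp$ is bounded, is supported in $|y'|<1$, and has integral zero in $y'$. Hence $|\nabla\Ext e|^2\le Cr^{-q-2}\int_{|y'-y|<r}|e(y')-e(y)|^2dy'$, and integration in $r$ and $y$ gives the first bound.

For $r\le1/2$ the function in \eqref{Commutator} is given by the integral above with the additional factor $\chi_0(y-ry')-\chi_0(y)=O(r)$. Its norm in $L^2(dy)$ is therefore at most $C\|e\|_{L^2(B_2')}$. For $r\ge1/2$ each of its two terms has norm at most $Cr^{-1}\|e\|_{L^2(B_2')}$. Now integrate the squares in $r$.
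\end{proof}

Let $g:\R^q\to\C$ have small Lipschitz constant, and put
\begin{equation*}
E=\Ext g,\qquad \Psi(z,y)=(z+E(z,y),y).
\end{equation*}
Then $|\nabla^kE|\le C_k\Lip(g)r^{1-k}$ for $k\ge1$. So $\Psi$ is a bi-Lipschitz map of $\R^n$, smooth for $z\neq0$, which takes the edge to the graph of $g$. If $u=\Phi\circ\Psi$, then $(A\Phi)\circ\Psi=A_gu$, where
\begin{equation}\label{Straightened}
\begin{gathered}
A_gu=\cA(\Psi,\nabla E)\nabla u+b(\Psi)u,\\
\cA(x,G)\nabla u=\sum_{j,k}a^j(x)\big[(I+G)^{-1}\big]_{kj}\partial_ku.
\end{gathered}
\end{equation}
Here $\nabla E$ is regarded as the Jacobian matrix of $(E,0)$.

Let $c\in S$ with $|c|=1$. We linearize $\cA(0,\nabla\Ext g)\nabla u$ at $u=z^{1/2}c$, $g=0$, in the direction $(w,e)$. If $E^1,E^2$ are the real components of $\Ext e$, the result is $A_0w-\sum_{k=1}^2a(dE^k)\partial_k(z^{1/2}c)$. Since $A_0\partial_k(z^{1/2}c)=0$, this equals
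\begin{equation}\label{Linearized}
\cL_c(w,e)=A_0\big(w-\tfrac12z^{-1/2}(\Ext e)c\big)\qquad(z\ne0).
\end{equation}
In particular $|\cL_c(0,e)|\le Cr^{-1/2}|\nabla\Ext e|$. By Lemma~\ref{ExtLemma}, $\|\cL_c(w,e)\|_s\le C\|(w,e)\|_s$. The substitution $(w,e)\mapsto(s^{-1/2}w(s\,\cdot),s^{-1}e(s\,\cdot))$ reduces statements about $\cL_c$ on $Q_s$ to the case $s=1$.

\section{The kernel bundle and the boundary condition}\label{sec-Kernel}

The odd homogeneous solutions of $\bar\partial W=0$ that are square integrable near $z=0$ but do not lie in $H^1$ are the functions $z^{-1/2}\tau$ with $\tau\in S$. They make up the fiber of the trace bundle. Using $2\bar\partial r=e^{i\vartheta}$ and the antilinearity of $T$, we find for $\tau=\tau(y)$ that
\begin{equation}\label{Kernels}
\begin{aligned}
A_0\big(z^{-1/2}e^{-r|D|}\tau\big)&=\bar z^{-1/2}e^{-r|D|}(T-|D|)\tau,\\
A_0^\star\big(\bar z^{-1/2}e^{-r|D|}\tau\big)&=z^{-1/2}e^{-r|D|}(T+|D|)\tau.
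\end{aligned}
\end{equation}
So the kernel bundle of the normal family is the positive eigenspace of the symbol of $T$. The traces occurring in \eqref{Linearized} take values in $\C c$, and this line is isotropic:
\begin{equation}\label{Isotropic}
\langle\gamma_j(\zeta c),\zeta'c\rangle=\langle\gamma_jc,\zeta\zeta'c\rangle=0\qquad(\zeta,\zeta'\in\C).
\end{equation}
The last equality holds because $\gamma_j$ and $J\gamma_j$ are both skew. The next proposition turns this into an estimate.

\begin{proposition}\label{Coercive}
If $w\in H^1$ and $e\in H^{1/2}(\R^q)$ have compact support and $|c|=1$, then
\begin{equation*}
\|\nabla w\|_{L^2}+[e]_{\R^q}\le C\|\cL_c(w,e)\|_{L^2}.
\end{equation*}
\end{proposition}

\begin{proof}
By density we may assume that $w$ and $e$ are smooth and that $w$ vanishes near the edge. Let $W=w-\frac12z^{-1/2}(\Ext e)c$ and $\tau=-\frac12ec$, so that $W=z^{-1/2}(\tau+O(r))$ as $r\to0$. By \eqref{Isotropic}, $\langle T\tau,\tau\rangle=0$ pointwise. Hence
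\begin{equation*}
m:=\big((|D|-T)\tau,\tau\big)_{L^2(\R^q)}=\tfrac14\big\||D|^{1/2}e\big\|^2_{L^2},
\end{equation*}
which is a positive constant multiple of $[e]_{\R^q}^2$.

Put $\tau^\star=(T-|D|)\tau$ and $\psi=\bar z^{-1/2}e^{-r|D|}\tau^\star$. Since $(T+|D|)\tau^\star=0$, \eqref{Kernels} gives $A_0^\star\psi=0$. Since $(T-|D|)^2=2|D|(|D|-T)$,
\begin{equation*}
\|\psi\|_{L^2}^2=2\pi\int_0^\infty\|e^{-r|D|}\tau^\star\|^2\,dr=\pi\big(|D|^{-1}\tau^\star,\tau^\star\big)=2\pi m.
\end{equation*}
Apply Green's formula on $\{\delta<r<R\}$. We have $a(dr)=e^{i\vartheta}$ and $e^{i\vartheta}z^{-1/2}=\bar z^{-1/2}$. The term at $r=R$ is $O(\|e^{-R|D|}\tau^\star\|)$ and tends to zero as $R\to\infty$. Letting also $\delta\to0$ we get
\begin{equation*}
(A_0W,\psi)_{L^2}=-2\pi(\tau,\tau^\star)=2\pi m.
\end{equation*}
Therefore $2\pi m\le\|A_0W\|^2_{L^2}$, which is the bound for $e$. The bound for $w$ follows from $A_0w=\cL_c(w,e)-\cL_c(0,e)$, \eqref{Minimal}, and Lemma~\ref{ExtLemma}.
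\end{proof}

\begin{corollary}\label{Local}
There is $\eps_*>0$ with the following property. If $|c|=1$, $\|(w,e)\|_s<\infty$, and
\begin{equation*}
|\cL_c(w,e)|\le\eps_*\big(|\nabla w|+r^{-1/2}|\nabla\Ext e|\big)+F\quad\text{in }Q_s,
\end{equation*}
then
\begin{equation*}
\|(w,e)\|_{s/4}\le C\big(\|F\|_s+s^{-1}\|w\|_s+s^{-1-q/2}\|e\|_{L^2(B'_{2s})}\big).
\end{equation*}
\end{corollary}

\begin{proof}
Let $s=1$ and $m=\|w\|_{L^2(Q_1)}+\|e\|_{L^2(B_2')}$. By \eqref{Commutator}, $\cL_c(\chi w,\chi_0e)$ differs from $\chi\cL_c(w,e)$ by at most $Cm$ in $L^2$. The hypothesis and Lemma~\ref{ExtLemma} give
\begin{equation*}
\|\chi\cL_c(w,e)\|_{L^2}\le C\eps_*\big(\|\nabla(\chi w)\|_{L^2}+[\chi_0e]_{\R^q}\big)+Cm+\|F\|_1.
\end{equation*}
Apply Proposition~\ref{Coercive} to $(\chi w,\chi_0e)$ and absorb the first term.
\end{proof}

\section{The linearized problem}\label{sec-Linear}

For $\dot c\in S$ and a real linear map $\dot\ell:\R^q\to\C$, $\dot\ell(y)=\sum\dot\ell_jy_j$, define
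\begin{equation}\label{LinearModel}
v_{\dot c,\dot\ell}=z^{1/2}\dot c+\tfrac12\bar z^{1/2}\sum_j\gamma_j(\dot\ell_jc).
\end{equation}
Direct computation gives $\cL_c(v_{\dot c,\dot\ell},\dot\ell)=0$. These are all the solutions $(v,\dot\ell)$ in which $v$ is an odd homogeneous function of $z$ of degree $1/2$. Indeed, two such solutions with the same $\dot\ell$ differ by a holomorphic function of that degree.

\begin{lemma}\label{LinearDecay}
For each $\beta\in(0,1)$ there are $\theta\in(0,1/4)$ and $C$ with the following property. If $|c|=1$ and $\|(w,e)\|_s<\infty$, then there are $\dot c$, $\dot\ell$ with $|\dot c|+|\dot\ell|\le C\|(w,e)\|_s$ and
\begin{equation*}
\|(w-v_{\dot c,\dot\ell},e-\dot\ell)\|_{\theta s}\le\tfrac14\theta^\beta\|(w,e)\|_s+C\|\cL_c(w,e)\|_s.
\end{equation*}
If $e=0$, one can take $\dot\ell=0$.
\end{lemma}

\begin{proof}
We may take $s=1$ and center $0$, and assume that $e$ has mean zero on $B_2'$. Fix $\beta'\in(\beta,1)$.

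Suppose first that $\cL_c(w,e)=0$ and $\|(w,e)\|_1\le1$. Tangential differences of $(w,e)$ solve the same equation. Corollary~\ref{Local} and \eqref{HalfGain} give, by induction on $M$,
\begin{equation*}
\|\Delta_h^M(w,e)\|_{8^{-M}}\le C_M|h|^{M/2}\quad\text{for small }h.
\end{equation*}
Take $M$ large, and use \eqref{Hardy} and Sobolev's inequality in $y$. On a fixed smaller cylinder we obtain
\begin{equation}\label{TangentialBounds}
|\partial_y^\nu e|\le C,\qquad\sup_y\|r^{-1}\partial_y^\nu w(\cdot,y)\|_{L^2}\le C\qquad(|\nu|\le4).
\end{equation}

The function $W=w-\frac12z^{-1/2}(\Ext e)c$ solves $A_0W=0$ for $z\ne0$, so it is harmonic there. The mean value inequality on balls of radius $r/2$ gives $|\partial_y^\nu W|\le Cr^{-1/2}$. Thus $H=z^{1/2}W$ is single valued, the functions $\partial_y^\nu H$ are bounded, and
\begin{equation*}
2\bar\partial H=-e^{i\vartheta}TH.
\end{equation*}
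For fixed $y$ this equation holds across $z=0$, because $H$ is bounded. Hence $\partial_y^\nu H$ is bounded in $C^{\beta'}$ as a function of $z$, for $|\nu|\le3$. By \eqref{TangentialBounds}, $H_0=H|_{z=0}$ equals $-\frac12ec$. Next,
\begin{equation*}
2\bar\partial(H+rTH_0)=-e^{i\vartheta}T(H-H_0).
\end{equation*}
The right hand side is $C^{\beta'}$ in $z$ and vanishes at $z=0$. The Schauder estimate for $\bar\partial$ gives
\begin{equation*}
H=H_0+zH_1(y)-rTH_0+O(r^{1+\beta'}).
\end{equation*}
The same argument applies to $\partial_yH$, so $H_1$ is bounded and Lipschitz.

Since $\phi$ is even, $\Ext e=e+O(r^2)$. With $\dot c=H_1(0)$ and $\dot\ell=de(0)$ we conclude that
\begin{equation*}
|w-v_{\dot c,\dot\ell}|\le Cr^{1/2}(|y|+r^{\beta'}),\qquad|e-e(0)-\dot\ell|\le C|y|^2.
\end{equation*}
Corollary~\ref{Local} on $Q_{4\theta}$ now yields $\|(w-v_{\dot c,\dot\ell},e-\dot\ell)\|_\theta\le C\theta^{\beta'}$. Fix $\theta$ so that this is at most $\frac18\theta^\beta$. Note that $|\dot c|+|\dot\ell|\le C$, and that $\dot\ell=0$ if $e=0$.

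We claim that there is $\delta>0$ such that the bound $\frac14\theta^\beta$ can be achieved, with the same bound on $\dot c$ and $\dot\ell$, whenever $\|(w,e)\|_1=1$ and $\|\cL_c(w,e)\|_1\le\delta$. Otherwise there are counterexamples $(w_k,e_k)$, $c_k$ with $\|\cL_{c_k}(w_k,e_k)\|_1\to0$. Along a subsequence $c_k\to c$, and $(w_k,e_k)$ converges weakly, and strongly in $L^2$, to a solution $(w,e)$ of $\cL_c(w,e)=0$. Corollary~\ref{Local} applied to the difference gives $\|(w_k-w,e_k-e)\|_{1/4}\to0$. This contradicts the first part of the proof. The same reasoning applies among pairs with $e=0$.

Finally, if $\|\cL_c(w,e)\|_1>\delta\|(w,e)\|_1$, the assertion holds with $\dot c=0$, $\dot\ell=0$ and a large $C$.
\end{proof}

\section{Flat edges}\label{sec-Flat}

We need exact solutions with frozen coefficients along a tilted edge. Let $x_0\in\R^n$ and the linear map $\ell:\R^q\to\C$ be small. For a function $v$ of $z$ alone, the equation $\cA(x_0,\nabla\ell)\nabla v=0$ reads
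\begin{equation*}
a(\omega^1)\partial_1v+a(\omega^2)\partial_2v=0,\qquad\omega^k=dz^k-d\ell^k,
\end{equation*}
with $a$ evaluated at $x_0$. Let $\tilde\omega^1,\tilde\omega^2$ be obtained from $\omega^1,\omega^2$ by the Gram--Schmidt process in the metric at $x_0$. Let $\zeta^1,\zeta^2$ be the corresponding linear combinations of $z^1,z^2$, and put $\zeta=\zeta^1+i\zeta^2$. The equation becomes the Cauchy--Riemann equation in $\zeta$ for the complex structure $J'=a(\tilde\omega^1)^Ta(\tilde\omega^2)$. It is solved by
\begin{equation*}
V(x_0,\ell,c')=\big(\operatorname{Re}\zeta^{1/2}+J'\operatorname{Im}\zeta^{1/2}\big)c',\qquad c'\in S.
\end{equation*}
This odd homogeneous function depends smoothly on the parameters, and $V(0,0,c')=z^{1/2}c'$.

Differentiating the equation shows that the derivative of $V$ at $(0,0,c)$ with respect to $(\ell,c')$, paired with the variation of $\ell$, solves the linearized problem. It therefore has the form \eqref{LinearModel}, and every function \eqref{LinearModel} arises in this way. Consequently, if $|x_0|+|\ell|+|c'-c|\le2\eps$ and $m=|\dot c|+|\dot\ell|$ is small, there is $c''$ with
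\begin{equation}\label{Update}
\begin{gathered}
|c''-c'|\le Cm,\\
\big\|\nabla\big(V(x_0,\ell+\dot\ell,c'')-V(x_0,\ell,c')-v_{\dot c,\dot\ell}\big)\big\|_s\le C(\eps+m)m.
\end{gathered}
\end{equation}

The following proposition allows an error $F$ that is small above a scale $\sigma$. This will let us use it before $Z$ is known to be a graph.

\begin{proposition}\label{Iteration}
There are $\eps_0,\eta_0>0$ with the following property. Let $|c|=1$, $0<\eta\le\eta_0$ and $0\le\sigma\le\rho/4$. Suppose that $\Lip(g)\le\eps_0$ and $\Psi(Q_\rho(y_0))\subset\{|x|<\eta\}$. Let $u\in H^1(Q_\rho(y_0))$ solve $A_gu=F$, and assume, with all norms centered at $y_0$, that
\begin{gather}
\rho^{-1}\|u-z^{1/2}c\|_\rho+\rho^{-1}\osc_{B'_{2\rho}(y_0)}g\le\eta,\label{Close}\\
\|F\|_s\le\eta(\sigma/s)^{1/4}s^{-1}\|u\|_s\quad\text{for all positive }s\in[\sigma,\rho].\label{Error}
\end{gather}
Put $x_0=\Psi(0,y_0)$. Then for each positive $s\in[\sigma,\rho/4]$ there are $c_s$, $\ell_s$ with $|c_s-c|+|\ell_s|\le C\eta$ and
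\begin{equation}\label{Decay}
\|(u-V(x_0,\ell_s,c_s),g-\ell_s)\|_s\le C\eta\big((s/\rho)^{1/2}+(\sigma/s)^{1/4}\big).
\end{equation}
If $\sigma=0$, then $c_s$ and $\ell_s$ can be chosen independent of $s$.
\end{proposition}

\begin{proof}
Note that $\rho\le C\eta$. Let $|c'-c|+|\ell|\le\eps_0$, and put $v=V(x_0,\ell,c')$, $w=u-v$, $e=g-\ell$. Since $\cA(x_0,\nabla\ell)\nabla v=0$,
\begin{align*}
F={}&\cA(\Psi,\nabla E)\nabla w+\big[\cA(x_0,\nabla E)-\cA(x_0,\nabla\ell)\big]\nabla v\\
&+\big[\cA(\Psi,\nabla E)-\cA(x_0,\nabla E)\big]\nabla v+b(\Psi)u.
\end{align*}
The first term is $A_0w+O(\eps_0|\nabla w|)$. We have $\nabla E-\nabla\ell=\nabla\Ext e$ and $|\nabla(v-z^{1/2}c)|\le C\eps_0r^{-1/2}$, so the second term is $\cL_c(0,e)+O(\eps_0r^{-1/2}|\nabla\Ext e|)$. The third term is $O(sr^{-1/2})$ on $Q_s$. Hence on $Q_s$
\begin{equation}\label{Perturbation}
|\cL_c(w,e)|\le C\eps_0\big(|\nabla w|+r^{-1/2}|\nabla\Ext e|\big)+C\big(sr^{-1/2}+|u|\big)+|F|.
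\end{equation}
We require $C\eps_0\le\eps_*$.

Let $\theta$ be given by Lemma~\ref{LinearDecay} for $\beta=1/2$, and put $s_j=\theta^j\rho/4$. We construct parameters $(c_j,\ell_j)$, and write $X_j$ for the left hand side of \eqref{Decay} with these parameters and $s=s_j$. Start with $c_0=c$ and $\ell_0=0$. Corollary~\ref{Local}, applied with $e=g-g(y_0)$, together with \eqref{Close}, \eqref{Error} and \eqref{Perturbation}, gives $X_0\le C\eta$.

Suppose that $s_j\ge\sigma$, $X_j\le\eps_0$ and $|c_j-c|+|\ell_j|\le\eps_0$. Then $s_j^{-1}\|u\|_{s_j}\le C$ by \eqref{Hardy}, and \eqref{Perturbation} gives
\begin{equation*}
\|\cL_c(w,e)\|_{s_j}\le C\eps_0X_j+C\big(s_j+\eta(\sigma/s_j)^{1/4}\big).
\end{equation*}
Lemma~\ref{LinearDecay} and \eqref{Update} provide new parameters with
\begin{equation*}
|c_{j+1}-c_j|+|\ell_{j+1}-\ell_j|\le CX_j
\end{equation*}
and
\begin{equation*}
X_{j+1}\le\big(\tfrac14\theta^{1/2}+C\eps_0\big)X_j+C\eta\big(\theta^j+(\sigma/s_j)^{1/4}\big).
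\end{equation*}
Fix $\eps_0$ so that the first parenthesis is at most $\frac12\theta^{1/2}$. Then $X_j\le C\eta(\theta^{j/2}+(\sigma/s_j)^{1/4})$, and the sum of the $X_j$ with $s_j\ge\sigma$ is at most $C\eta$. So for small $\eta_0$ the inductive assumptions persist as long as $s_j\ge\sigma$.

For $s_{j+1}<s\le s_j$ we use the parameters $(c_j,\ell_j)$. If $\sigma=0$, the parameters converge at the rate $\eta\theta^{j/2}$, and we may use their limit for all $s$.
\end{proof}

\section{Tangential regularity}\label{sec-Tangential}

\begin{proposition}\label{Smooth}
There is $\eta_1>0$ with the following property. If the hypotheses of Proposition~\ref{Iteration} hold with $F=0$ and $\eta\le\eta_1$, then $g$ is $C^\infty$ in $B'_{\rho/2}(y_0)$. For each $y$ in this ball, $\|\nabla u\|_{s,y}$ has a positive finite limit as $s\to0$.
\end{proposition}

The proof has two parts. We first obtain H\"older regularity in $y$, uniformly up to the edge, and then gain a quarter of a derivative at a time. From now on in this section constants may depend on $u$, $g$ and $\rho$, except those that multiply $\eta$ or $\eps_0$.

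\begin{lemma}\label{Holder}
Under these hypotheses the last assertion of Proposition~\ref{Smooth} holds. Near each point $(0,y_1)$ with $y_1\in B'_{\rho/2}(y_0)$, the function
\begin{equation*}
\cU=\big(r^{1/2}\nabla u,\ r^{1/2}u,\ \nabla E,\ E\big)
\end{equation*}
is bounded and is $C^{1/2}$ in $y$ uniformly in $z$. Moreover $|\nabla(u-z^{1/2}c)|\le\eps_0r^{-1/2}$ near that point.
\end{lemma}

\begin{proof}
Proposition~\ref{Iteration} applies at each center $y\in B'_{\rho/2}(y_0)$, with radius $\rho/2$, with $\sigma=0$, and with $C\eta$ in place of $\eta$. It gives $v_y=V(\Psi(0,y),\ell_y,c_y)$ such that $|c_y-c|+|\ell_y|\le C\eta$ and
\begin{equation}\label{Campanato}
\|(u-v_y,g-\ell_y)\|_{s,y}\le Cs^{1/2}.
\end{equation}
In particular $\|\nabla u\|_{s,y}\to\|\nabla v_y\|_1>0$.

Comparing \eqref{Campanato} at $y$ and $y'$ with $s\sim|y-y'|$ shows that $\ell_y$ and $c_y$ are $C^{1/2}$ functions of $y$. By Poincar\'e's inequality, $g$ differs on $B'_s(y)$ from an affine function of slope $\ell_y$ by $O(s^{3/2})$ in quadratic mean. Campanato's theorem gives $g\in C^{1,1/2}$ with $dg(y)=\ell_y$. Since $\nabla E$ is an average of $dg$, the assertion about $E$ and $\nabla E$ follows.

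Consider the ball of radius $r/2$ about $(z,y)$. On it $|\nabla^k(\nabla E-\nabla\ell_y)|\le C_kr^{1/2-k}$, and therefore $|\nabla^kA_gv_y|\le C_kr^{-k}$. By \eqref{Campanato} and \eqref{Hardy}, the quadratic mean of $u-v_y$ on this ball is $O(r)$. After rescaling to unit size, $A_g$ is elliptic with uniformly smooth coefficients. Interior estimates give $|\nabla^k(u-v_y)|\le C_kr^{1-k}$ at $(z,y)$. Thus
\begin{equation*}
|r^{1/2}\nabla u-r^{1/2}\nabla v_y|\le Cr^{1/2},\qquad|\partial_y(r^{1/2}\nabla u)|\le Cr^{-1/2}.
\end{equation*}
Use the first bound when $|y-y'|\ge r$ and the second when $|y-y'|\le r$. This proves the H\"older estimate for $r^{1/2}\nabla u$, and the one for $r^{1/2}u$ follows. The first bound also gives the last assertion, if $\eta_1$ and $r$ are small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Smooth}]
Fix $y_1\in B'_{\rho/2}(y_0)$ and center all cylinders there. Consider the statement
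\begin{equation}\label{Induction}
\|\Delta_h^M(u,g)\|_s\le C|h|^m\quad\text{for some }M,\text{ some }s>0,\text{ and all small }h.
\end{equation}
It holds for $m=0$. We show that if it holds for $m$, then it holds for $m+\frac14$. This will give $g\in H^k$ near $y_1$ for every $k$. As $y_1$ is arbitrary, $g$ is then smooth. The cylinder is shrunk finitely many times below without further mention.

Assume \eqref{Induction}. Increase $M$ by one, and use \eqref{HalfGain} and Lemma~\ref{ExtLemma}. We obtain $\|\Delta_h^M\cU\|_*\le C|h|^m$ and
\begin{equation}\label{Lower}
\|\Delta_h^{M'}u\|_{L^2}+\|\Delta_h^{M'}g\|_{L^2}\le C|h|^{m+1/2}\qquad(M'\ge M).
\end{equation}
For large $\lambda$ put
\begin{equation*}
\cV=(-1)^M\int\big(\Delta_{y'/\lambda}^M\,\cU\big)\phi(y')\,dy',\qquad\cU_\lambda=\cU-\cV.
\end{equation*}
Then $\cU_\lambda$ is the convolution of $\cU$ in $y$ with a smooth kernel at scale $1/\lambda$. With Lemma~\ref{Holder} we get
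\begin{equation*}
|\partial_y^\nu\cU_\lambda|\le C_\nu\lambda^{|\nu|},\qquad|\cV|\le C\lambda^{-1/2},\qquad\|\cV\|_*\le C\lambda^{-m}.
\end{equation*}

By \eqref{Straightened}, the equation $r^{1/2}A_gu=0$ has the form $\cF(z,y,\cU)=0$, where $\cF$ is smooth in $(y,\cU)$ uniformly in $z$. Let $\cF'$ be its derivative with respect to $\cU$, evaluated along $\cU$. This is bounded and $C^{1/2}$ in $y$. Taylor's formula gives
\begin{equation*}
\cF'\cV=-\cF(z,y,\cU_\lambda)+O(|\cV|^2).
\end{equation*}
Apply $\Delta_h^{M'}$ to this identity. The first term on the right contributes $O((\lambda|h|)^{M'})$ pointwise, and the second contributes $O(\lambda^{-m-1/2})$ in the norm $\|\cdot\|_*$. On the left, commuting $\Delta_h^{M'}$ with $\cF'$ costs $O(|h|^{1/2}\lambda^{-m})$ in that norm. Replacing $\Delta_h^{M'}\cV$ by $\Delta_h^{M'}\cU$ costs $O((\lambda|h|)^{M'})$ pointwise.

Take $\lambda=|h|^{\kappa-1}$, where $\kappa>0$ is so small that $(1-\kappa)(m+\frac12)\ge m+\frac14$. Then take $M'\ge M$ with $\kappa M'\ge m+\frac14$. The measure $dx/r$ is finite on cylinders, so
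\begin{equation}\label{Paralinear}
\|\cF'\Delta_h^{M'}\cU\|_*\le C|h|^{m+1/4}.
\end{equation}

Let $(w,e)=\Delta_h^{M'}(u,g)$. Then $\Delta_h^{M'}\cU=(r^{1/2}\nabla w,r^{1/2}w,\nabla\Ext e,\Ext e)$. The last assertion of Lemma~\ref{Holder} and the smallness of $\Psi$ and $\nabla E$ give
\begin{multline*}
\big|\cL_c(w,e)-r^{-1/2}\cF'\Delta_h^{M'}\cU\big|\\
\le C\eps_0\big(|\nabla w|+r^{-1/2}|\nabla\Ext e|\big)+C\big(|w|+r^{-1/2}|\Ext e|\big).
\end{multline*}
We may assume that $\eps_0$ was chosen so that $C\eps_0\le\eps_*$ here as well. Corollary~\ref{Local}, \eqref{Lower} and \eqref{Paralinear} now give \eqref{Induction} for $m+\frac14$.
\end{proof}

\section{The singular set}\label{sec-Main}

We can now prove the two main theorems. The first uses nothing from the appendix.

\begin{theorem}\label{C1Theorem}
Let $A$ be of Dirac type on a manifold $\M$ of dimension $n\ge3$. Let $Z$ be a closed $C^1$ submanifold of codimension two, and let $\I\to\M\setminus Z$ have monodromy $-1$ around $Z$. Suppose that $\Phi$ is a section of $S\otimes\I$ with $A\Phi=0$ in $\M\setminus Z$ and $|\Phi|,|\nabla\Phi|\in L^2_\loc(\M)$. Then $\ord\Phi\ge1/2$ on $Z$.

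Let $p\in Z$ and let $k\ge0$ be an integer. Suppose that $\ord\Phi\ge k+\frac12$ at all points of $Z$ near $p$, and that $\ord_p\Phi<k+\frac32$. Then near $p$ the set $Z$ is a $C^\infty$ submanifold on which $\ord\Phi=k+\frac12$.
\end{theorem}

\begin{proof}
Choose coordinates at $p$ in which $Z$ is the graph of a $C^1$ function $g$ with $g(0)=0$ and $dg(0)=0$. Cut off $g$ away from $0$ so that $\Lip(g)\le\eps_0$, and put $u=\Phi\circ\Psi$. Given $\eps>0$, if $|y_0|$ and $s$ are small enough, then
\begin{equation}\label{AlmostFlat}
|A_0u|\le\eps|\nabla u|+C|u|\ \text{ in }Q_s(y_0),\qquad\|A_0u\|_{s,y_0}\le2\eps\|\nabla u\|_{s,y_0}.
\end{equation}
By \eqref{Hardy} and Corollary~\ref{Local} with $e=0$, we have $\|u\|_s\le2s\|\nabla u\|_s$ and $s\|\nabla u\|_{s/4}\le C\|u\|_s$. Hence at the point $x_0=\Psi(0,y_0)$,
\begin{equation}\label{OrderGradient}
\ord_{x_0}\Phi=1+\ord_{x_0}\nabla\Phi=\tfrac12+\liminf_{s\to0}\frac{\log\|\nabla u\|_{s,y_0}}{\log s}.
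\end{equation}

Let $Y(s,y_0)=\min_{c\in S}\|\nabla(u-z^{1/2}c)\|_{s,y_0}$, and fix small numbers $\eta_2,\rho_2>0$. Call a point $y_0\in B'_{\rho_2}(0)$ \emph{good} if $Y(s,y_0)<\eta_2\|\nabla u\|_{s,y_0}$ for some $s<\rho_2$. In that case the minimizing $c$ has $|c|\ge C^{-1}\|\nabla u\|_{s,y_0}$. By \eqref{Hardy}, $u/|c|$ satisfies the hypotheses of Proposition~\ref{Smooth} with $\rho=s$, provided $\eta_2$ and $\rho_2$ are small. So near a good point $g$ is smooth and the order is $1/2$.

Now let $\beta\in(0,1)$. Apply Lemma~\ref{LinearDecay} to the pair $(u-z^{1/2}c,0)$ with the minimizing $c$. By \eqref{AlmostFlat},
\begin{equation*}
Y(\theta s,y_0)\le\tfrac14\theta^\beta Y(s,y_0)+C\eps\|\nabla u\|_{s,y_0}.
\end{equation*}
If $y_0$ is not good, the right hand side is at most $\theta^\beta Y(s,y_0)$ once $\eps$ is small. Iteration gives
\begin{equation}\label{Degenerate}
\|\nabla u\|_{s,y_0}\le\eta_2^{-1}Y(s,y_0)\le C_\beta s^\beta.
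\end{equation}
This holds uniformly for all points $y_0$ that are not good and lie in a neighborhood of $0$ depending on $\beta$. In particular, either $0$ is good or $\ord_p\Phi\ge3/2$. This proves the first assertion and the case $k=0$.

Let $k\ge1$ and argue by induction. No point near $0$ is good, so \eqref{Degenerate} with $\beta=3/4$ holds at all of them. By \eqref{Hardy} and interior estimates for $A$,
\begin{equation*}
|\Phi|\le C\dist(\cdot,Z)^{5/4},\qquad|\nabla^2\Phi|\le C\dist(\cdot,Z)^{-3/4}
\end{equation*}
near $p$. The last function is square integrable. So $\Phi_1=(\Phi,\partial_1\Phi,\dots,\partial_n\Phi)$ has square integrable gradient near $p$. Since
\begin{equation*}
A\partial_l\Phi=-\sum_j(\partial_la^j)\partial_j\Phi-(\partial_lb)\Phi,
\end{equation*}
$\Phi_1$ is annihilated by an operator of Dirac type. By \eqref{OrderGradient}, $\ord\Phi_1=\ord\Phi-1$ on $Z$ near $p$. The case $k-1$ applied to $\Phi_1$ finishes the proof.
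\end{proof}

\begin{theorem}\label{MainTheorem}
Let $(Z,\I,\Phi)$ be a $\Zt$ harmonic spinor, as in \eqref{Spinor}, on a Riemannian manifold of dimension three or four.
\begin{enumerate}[\rm(a)]
\item We have $\ord\Phi\ge1/2$ on $Z$. The set where $\ord\Phi=1/2$ is open in $Z$ and is a $C^\infty$ submanifold of codimension two.
\item There is an open subset of $Z$, dense in $Z_\br$, which is a $C^\infty$ submanifold of codimension two.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of {\rm(b)}]
Let $Z_1$ be Taubes' $C^1$ submanifold, see (T4) in Appendix~\ref{app-Frequency}. Its points lie in $Z_\br$, so the monodromy around it is $-1$. Let $U$ be a nonempty open subset of $Z_1$. The order is finite by (T1), so there is a largest integer $k\ge0$ with $\ord\Phi\ge k+\frac12$ on $U$. Some point of $U$ has order less than $k+\frac32$, and Theorem~\ref{C1Theorem} applies there. So the smooth points are dense in $Z_1$, and hence in $Z_\br$.
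\end{proof}

\begin{proof}[Proof of {\rm(a)}]
The lower bound is Lemma~\ref{Minimum}. Let $\ord_p\Phi=1/2$. Put $\eps_1=\eps_0/4$, where we may assume $\eps_0\le1/10$. We will choose, in this order, a small $\eta\le\min(\eta_0,\eta_1)$, a large $K$, and a small $\eps\le\eta$. The constants $C$ below do not depend on these choices.

Let $R$, the planes $\Pi(x,t)$, and the numbers $\mu(x,t)$ be given by Lemma~\ref{Pinching} for this $\eps$. We measure the angle between two planes by the norm of the difference of their orthogonal projections. The lemma has the following consequences for $x\in Z\cap B_R$ and $t\le R$.
\begin{enumerate}[(i)]
\item The set $Z\cap B_{10t}(x)$ lies within $\eps t$ of $x+\Pi(x,t)$.
\item Every disc of radius $t$ that is normal to $x+\Pi(x,t)$ and centered at a point of this plane in $B_t(x)$ meets $Z$.
\item If $x'\in Z\cap B_{8t}(x)\cap B_R$ and $t/2\le t'\le t$, then both the angle between $\Pi(x',t')$ and $\Pi(x,t)$ and the number $|\log(\mu(x',t')/\mu(x,t))|$ are at most $C\eps$.
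\end{enumerate}
Statement (i) holds because $|\Phi|=0$ on $Z$, and (ii) because the monodromy around the disc is $-1$. Statement (iii) follows by comparing the two approximations of $|\Phi|$ on $B_t(x')$.

Call $(x,t)$ admissible if $x\in Z$ and $B_{20t}(x)\subset B_R$. Let $\Lambda$ be the infimum of $t/\delta$ over all admissible $(x,t)$ and all $\delta<t$ such that the angle between $\Pi(x,\delta)$ and $\Pi(x,t)$ exceeds $\eps_1$. By (iii), $\Lambda\to\infty$ as $\eps\to0$. We claim that in fact $\Lambda=\infty$.

Suppose not, and choose such $x,t,\delta$ with $t/\delta\le2\Lambda$. Rotate the coordinates so that $\Pi(x,t)=\{z=0\}$, and write $x=(z_0,y_0)$. If $x'\in Z\cap B_{2t}(x)$, then $(x',t/2)$ is admissible. By the definition of $\Lambda$ and by (iii), the planes $\Pi(x',s)$ with $\delta<s\le t/2$ make an angle at most $\eps_1+C\eps$ with $\{z=0\}$. Let $x'=(z',y')$ and $x''=(z'',y'')$ lie in $Z\cap B_{2t}(x)$. Using (i) at $x'$ with $s=\min(|x'-x''|,t/2)$, we get
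\begin{equation}\label{TwoPoints}
|z'-z''|\le\eps_0|y'-y''|\qquad\text{if }|x'-x''|\ge2\delta.
\end{equation}

By Kirszbraun's theorem, a maximal $2\delta$-separated subset of $Z\cap B_{2t}(x)$ lies on the graph of a function $g$ with $\Lip(g)\le\eps_0$. Every point $(z,y)$ of $Z\cap B_{2t}(x)$ then satisfies $|z-g(y)|\le C\delta$. By (ii) there is such a point over each $y\in B'_t(y_0)$. By (i), $|g-z_0|\le C(\eps t+\delta)$ on that ball.

Let $\rho=t/2$. In $Q_\rho(y_0)$ the set $\Psi^{-1}(Z)$ is contained in $\{r<C_1\delta\}$ for some constant $C_1$. Choose a smooth function $\omega(r)$ that vanishes for $r\le2C_1\delta$, equals $1$ for $r\ge3C_1\delta$, and satisfies $|\omega'|\le C/\delta$. Put
\begin{equation*}
u=\mu(x,t)^{-1}\,\omega\cdot(\Phi\circ\Psi),\qquad F=A_gu.
\end{equation*}
The monodromy around $\{r=\rho/2\}$ is $-1$, so $u$ is an odd function in $H^1(Q_\rho(y_0))$. We have $|E-z_0|\le C(\eps t+\delta)$ in this cylinder. By Lemma~\ref{Pinching}, there is $c$ with $|c|=1$ for which the left hand side of \eqref{Close} is at most $C(\eps+\delta/t)^{1/2}$. This is at most $\eta$ when $\eps$ is small. Also $\Psi(Q_\rho(y_0))\subset B_R\subset B_\eta$.

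We check \eqref{Error} with $\sigma=K\delta$. Note that $\sigma\le\rho/4$ when $\eps$ is small. Let $\sig\mathstrut$% 
$s\in[\sigma,\rho]$, and put $\mu_s=\mu(x,s)/\mu(x,t)$. For small $\eps$, (iii) gives
\begin{equation*}
\mu(x',\delta')\le C(s/\delta)^{1/4}\mu(x,s)\qquad\text{for }x'\in Z\cap B_{8s}(x),\ \delta\le\delta'\le s.
\end{equation*}
The function $F$ is supported where $r\sim\delta$. On $Q_s$ it therefore satisfies $|F|\le C\delta^{-1/2}(s/\delta)^{1/4}\mu_s$, and so
\begin{equation*}
\|F\|_s\le C(\delta/s)^{1/4}\mu_s.
\end{equation*}
On the other hand, $\Psi$ maps the part of $Q_s$ where $r>s/2$ to points at distance at least $s/C$ from $x+\Pi(x,s)$. Hence $s^{-1}\|u\|_s\ge\mu_s/C$. So \eqref{Error} holds as soon as $CK^{-1/4}\le\eta$.

Proposition~\ref{Iteration} with $s=\sigma$ gives $\|(0,g)\|_\sigma\le C\eta$. By Poincar\'e's inequality, $g$ is within $C\eta\sigma$ of a constant on $B'_\sigma(y_0)$ in quadratic mean. Over that ball the graph of $g$ lies within $C\delta$ of $Z$, and hence within $C\delta+\eps\sigma$ of $x+\Pi(x,\sigma)$. It follows that $\Pi(x,\sigma)$ makes an angle at most $C(\eta+K^{-1}+\eps)$ with $\Pi(x,t)$. By (iii), the angle between $\Pi(x,\delta)$ and $\Pi(x,t)$ is then at most
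\begin{equation*}
C\big(\eta+K^{-1}+\eps\log K\big).
\end{equation*}
This is less than $\eps_1$ if $\eta$, $K$ and $\eps$ are chosen appropriately, which is a contradiction. Thus $\Lambda=\infty$.

Now take $x=p$ and $t=R/20$. The inequality in \eqref{TwoPoints} holds for all pairs of points of $Z\cap B_{2t}(p)$. Together with (ii), it shows that this set coincides over $B'_t(0)$ with the graph of a function $g$ with $\Lip(g)\le\eps_0$. As above, $u=\mu(p,t)^{-1}\Phi\circ\Psi$ satisfies \eqref{Close} with $\rho=t/2$. It lies in $H^1$ by \eqref{Spinor}, and now $F=0$. By Proposition~\ref{Smooth}, $g$ is smooth near $0$. By the same proposition and \eqref{OrderGradient}, the order is $1/2$ at all points of $Z$ near $p$.
\end{proof}

\begin{corollary}\label{Nondegenerate}
If, in the situation of Theorem~\ref{MainTheorem}, $|\Phi|\ge\kappa\dist(\cdot,Z)^{1/2}$ near $Z$ for some $\kappa>0$, then $Z$ is a $C^\infty$ submanifold of codimension two.
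\end{corollary}

\begin{proof}
Let $p\in Z$. A tangent spinor at $p$ has no zero on some ball. By (T2), there is a sequence $t_k\to0$ such that $B_{t_k}(p)$ contains a ball of radius comparable to $t_k$ that misses $Z$. On the concentric ball of half the radius, $|\Phi|\ge\kappa't_k^{1/2}$ with $\kappa'>0$ independent of $k$. Hence $\ord_p\Phi\le1/2$, and Theorem~\ref{MainTheorem}(a) applies.
\end{proof}

\appendix

\section{The frequency function}\label{app-Frequency}

Let $(Z,\I,\Phi)$ be a $\Zt$ harmonic spinor and $n\in\{3,4\}$. Put
\begin{equation*}
h(x,t)=t^{1-n}\int_{\partial B_t(x)}|\Phi|^2,\qquad N(x,t)=\frac{t^{2-n}}{h(x,t)}\int_{B_t(x)}|\nabla\Phi|^2.
\end{equation*}
The following results are due to Taubes \cite{Ta14}; see also \cite{Zh22}.

\begin{enumerate}[(T1)]
\item For small $t$, locally uniformly in $x$, we have $h>0$, $t\partial_t\log h=2N+O(t)$, and $N(x,s)\le(1+Ct)N(x,t)+Ct$ for $s\le t$. In particular $N(x)=\lim_{t\to0}N(x,t)$ exists, is finite, and equals $\ord_x\Phi$.

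\item Let $x_k\in Z$, $x_k\to p$ and $t_k\to0$. A subsequence of the rescalings $h(x_k,t_k)^{-1/2}\Phi(x_k+t_k\,\cdot)$ converges to a $\Zt$ harmonic spinor for the constant coefficient operator on $T_p\M$. The norms converge locally uniformly, and the frequency functions converge. On compact sets away from the zeros of the limit, the line bundles are eventually isomorphic and the sections converge smoothly. When $x_k=p$ the limit is called a tangent spinor at $p$.

\item A spinor on Euclidean space with $N(0,t)\equiv N_0$ is homogeneous of degree $N_0$. For such a spinor $N(x)\le N_0$ on the zero set. Equality holds exactly on the subspace $W$ of translations that leave the spinor invariant. A tangent spinor at a zero $x$ is invariant under $W+\R x$.

\item The set $Z_\br$ is the closure of an open subset of $Z$ which is an embedded $C^1$ submanifold of codimension two.
\end{enumerate}

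Call a spinor on Euclidean space \emph{cylindrical} if it has the form $z^{1/2}c$ with $|c|=1$ in some orthonormal coordinates. Its \emph{axis} is the plane $\{z=0\}$, and its norm is the square root of the distance to the axis.

\begin{lemma}\label{Minimum}
A homogeneous spinor on Euclidean space that vanishes at the origin has degree $N_0\ge1/2$. If $N_0=1/2$, it is a multiple of a cylindrical spinor. Consequently $N\ge1/2$ on $Z$ for every $\Zt$ harmonic spinor.
\end{lemma}

\begin{proof}
The degree is positive, because the norm is continuous and vanishes at the origin. We use induction on the codimension of $W$.

Suppose that the zero set equals $W$. The codimension cannot be less than two, since the spinor would then be locally constant off $W$. If it is two, the spinor is a holomorphic function $z^{N_0}c$ with $2N_0$ a positive integer. If it is at least three, the line bundle is trivial. The spinor is then harmonic off $W$ and locally bounded, so it is a polynomial and $N_0\ge1$.

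If there is a zero $x\notin W$, then $N(x)<N_0$ by (T3). The inductive hypothesis, applied to a tangent spinor at $x$, gives $N(x)\ge1/2$. So $N_0>1/2$. The last assertion follows by passing to tangent spinors.
\end{proof}

\begin{lemma}\label{Pinching}
Suppose that $N(p)=1/2$. Use normal coordinates at $p$ and an orthonormal frame of $S$. For every $\eps>0$ there is $R\in(0,\eps)$ with the following property. For each $x\in Z\cap B_R$ and $t\le R$ there are a number $\mu(x,t)>0$ and a cylindrical spinor $\Phi_0$, with axis $\Pi(x,t)$, such that
\begin{equation*}
\Phi'=\mu(x,t)^{-1}t^{-1/2}\Phi(x+t\,\cdot)
\end{equation*}
satisfies $\big||\Phi'|-|\Phi_0|\big|\le\eps$ on $B_{10}$. On the part of $B_{10}$ at distance more than $\eps$ from the axis, the two line bundles are isomorphic and $|\Phi'-\Phi_0|\le\eps$.
\end{lemma}

\begin{proof}
Otherwise the conclusion fails along sequences $x_k\to p$ in $Z$ and $t_k\to0$. Fix $\lambda>0$. By (T1) and the continuity of $N(x,t)$ in $x$,
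\begin{equation*}
\limsup_{k\to\infty}N(x_k,\lambda t_k)\le(1+Ct)N(p,t)+Ct
\end{equation*}
for every small $t$. The right hand side tends to $1/2$ as $t\to0$. By (T1) and Lemma~\ref{Minimum}, $\liminf_kN(x_k,\lambda t_k)\ge1/2$. So a limit given by (T2) has constant frequency $1/2$. By (T3) and Lemma~\ref{Minimum} it is a multiple of a cylindrical spinor. The convergence in (T2) then gives the conclusion for large $k$ along the subsequence, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BeWa25}
G.~Bera and T.~Walpuski, \emph{Dirac operators twisted by ramified Euclidean line bundles}, preprint, 2025.

\bibitem{Bo81}
J.-M.~Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{14} (1981), 209--246.

\bibitem{Do21}
S.~K.~Donaldson, \emph{Deformations of multivalued harmonic functions}, Q. J. Math. \textbf{72} (2021), 199--235.

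\bibitem{Gi83}
M.~Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Ann. of Math. Stud., vol.~105, Princeton University Press, 1983.

\bibitem{HaWa15}
A.~Haydys and T.~Walpuski, \emph{A compactness theorem for the Seiberg--Witten equation with multiple spinors in dimension three}, Geom. Funct. Anal. \textbf{25} (2015), 1799--1821.

\bibitem{KrMe16}
T.~Krainer and G.~A.~Mendoza, \emph{Boundary value problems for first order elliptic wedge operators}, Amer. J. Math. \textbf{138} (2016), 585--656.

\bibitem{Kr14}
B.~Krummel, \emph{Constant frequency and the higher regularity of branch sets}, arXiv:1410.7339.

\bibitem{KrWi13}
B.~Krummel and N.~Wickramasekera, \emph{Fine properties of branch point singularities: two-valued harmonic functions}, arXiv:1311.0923.

\bibitem{Ni75}
S.~M.~Nikol'skii, \emph{Approximation of Functions of Several Variables and Imbedding Theorems}, Springer, 1975.

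\bibitem{Pa23}
G.~J.~Parker, \emph{Deformations of $\mathbb Z_2$-harmonic spinors on $3$-manifolds}, arXiv:2301.06245.

\bibitem{Pa24}
\bysame, \emph{Gluing $\mathbb Z_2$-harmonic spinors and Seiberg--Witten monopoles on $3$-manifolds}, arXiv:2402.03682.

\bibitem{Tk23}
R.~Takahashi, \emph{The moduli space of $S^1$-type zero loci for $\mathbb Z/2$-harmonic spinors in dimension $3$}, Comm. Anal. Geom. \textbf{31} (2023).

\bibitem{Ta13}
C.~H.~Taubes, \emph{$PSL(2;\mathbb C)$ connections on $3$-manifolds with $L^2$ bounds on curvature}, Camb. J. Math. \textbf{1} (2013), 239--397.

\bibitem{Ta14}
\bysame, \emph{The zero loci of $\mathbb Z/2$ harmonic spinors in dimension $2$, $3$ and $4$}, arXiv:1407.6206.

\bibitem{TaWu20}
C.~H.~Taubes and Y.~Wu, \emph{Examples of singularity models for $\mathbb Z/2$ harmonic $1$-forms and spinors in dimension three}, arXiv:2001.00227.

\bibitem{Zh22}
B.~Zhang, \emph{Rectifiability and Minkowski bounds for the zero loci of $\mathbb Z/2$ harmonic spinors in dimension $4$}, Comm. Anal. Geom. \textbf{30} (2022).

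\end{thebibliography}
\end{document}
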